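# Uniform stability and asymptotics of the Kähler–Ricci flow on Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every Fano manifold the potentials of any two Kähler–Ricci flows stay a bounded distance apart in $C^0$ for all time. Consequently the multiplier ideal sheaves of Phong–Sesum–Sturm do not depend on the initial metric, and they are invariant under the full automorphism group. We also prove a polynomial rate of convergence in the Hamilton–Tian conjecture, and show that the potentials stay within $O(\log t)$ of a geodesic ray. The limit soliton may be singular.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n\ge2$. Let $\mathcal H$ be the space of smooth metrics $\phi$ on $-K_X$, in additive notation, with $\omega_\phi=i\partial\bar\partial\phi>0$. Then $e^{-\phi}$ is a volume form. Put

$$\mathrm{MA}(\phi)=\frac{\omega_\phi^n}{\int\omega_\phi^n},\qquad \mathcal L(\phi)=-\log\int e^{-\phi},\qquad \mu_\phi=e^{\mathcal L(\phi)-\phi},$$

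$$h_\phi=\log\frac{\mu_\phi}{\mathrm{MA}(\phi)},\qquad H(\phi)=\int h_\phi\,d\mu_\phi,\qquad H_*=\inf_{\mathcal H}H .$$

Here $h_\phi$ is the Ricci potential. A *flow* is a solution of
$$\dot\phi_t=-h_{\phi_t},\qquad t\ge 0 .$$
Its curvature $\omega_t$ satisfies $\dot\omega_t=\omega_t-\mathrm{Ric}\,\omega_t$.

Phong, Sesum and Sturm [PSS] sought an analogue of the destabilizing subsheaf of a vector bundle. When $X$ has no Kähler–Einstein metric, they obtained proper multiplier ideal sheaves from weak limits of the normalized potentials. Their construction uses an initial metric, and it gives invariance only under compact groups preserving that metric. Deciding whether the sheaves are intrinsic to $X$ calls for comparing two divergent flows up to a bounded error.

### Previously known results

- By the Hamilton–Tian conjecture, proved by Chen–Wang [CW] and Bamler [Bam], the flow subconverges to a possibly singular Kähler–Ricci soliton $Y$. Chen–Sun–Wang [CSW] proved that $Y$ is unique and attached a filtration of the anticanonical ring to the flow. Dervan–Székelyhidi [DS] proved that $H(\phi_t)\to H_*$.
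- Han–Li [HL] proved that the filtration and $Y$ are independent of the initial metric. This controls the difference of two flows up to $o(t)$.
- Sun–Wang [SW] obtained polynomial convergence when $Y$ is smooth, using a Łojasiewicz–Simon inequality. I know of no previous rate for singular $Y$.
- La Nave–Tian [LT] conjectured that a divergent flow is asymptotic to a geodesic ray. Darvas–He [DH] proved a weak form of this.
- For K-semistable $X$, Lam [Lam] proved that the flow stays at bounded Mabuchi distance from the inverse Monge–Ampère flow. When in addition $Y$ is smooth, he determined the flow up to bounded Mabuchi distance.

### New results

The following theorems hold for every Fano manifold.

**Theorem A (uniform stability).** For every $C^\infty$-compact set $\mathcal K\subset\mathcal H$ there is $C$ such that any two flows starting in $\mathcal K$ satisfy
$$\|\phi_t-\phi_t'\|_\infty\le C\|\phi_0-\phi'_0\|_\infty\qquad\text{for all }t\ge0 .$$

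Write $\nabla\nabla h$ for the $(2,0)$-part of the Hessian of $h$. It vanishes exactly on solitons.

**Theorem B (rate of convergence).** Along any flow, for $t\ge2$,
$$H(\phi_t)-H_*\le C\frac{\log^2t}{t^2},\qquad \int_t^\infty\|\nabla\nabla h\|_{L^2}\,d\tau\le C\frac{\log t}{\sqrt t}.$$
For sufficiently divisible $k$, there is a path of $L^2$-orthonormal bases of $H^0(X,-kK_X)$ for which the images $X_t\subset\mathbb P^N$ converge to $Y$ in the Hilbert scheme, with
$$\operatorname{dist}([X_t],[Y])\le C\,t^{-1/2}\log t .$$

**Theorem C (asymptotics).** There are an integer $k$, a basis $s_i$ of $H^0(X,-kK_X)$, real numbers $\lambda_i$ and a weak geodesic ray $r_t$ such that every flow satisfies, uniformly on $X$,
$$\phi_t=\frac1k\log\sum_ie^{\lambda_it}|s_i|^2+O(\log t)=r_t+O(\log t).$$
Moreover, as $t\to\infty$, the quantity $\operatorname{osc}_X(\phi_t-\phi_0)$ is

1. bounded, if $X$ has a Kähler–Einstein metric;
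2. comparable to $\log t$, if $X$ is K-semistable and has no such metric;
3. comparable to $t$, if $X$ is K-unstable.

In case 2, neither the error $O(\log t)$ nor the power $t^{-2}$ in Theorem B can be improved.

**Theorem D (intrinsic multiplier ideal sheaves).** For every sequence $t_j\to\infty$ there are a subsequence and a nonzero subspace $W\subset H^0(X,-kK_X)$ with the following property. For **every** flow, every $L^1$ limit point $\psi$ of $\phi_{t_j}-\sup(\phi_{t_j}-\phi_0)$ along the subsequence satisfies
$$\psi=\frac1k\log\sum|w_i|^2+O(1),$$
where $w_i$ is a basis of $W$. Thus $\mathcal J(p\psi)=\mathcal J(\mathfrak b_W^{p/k})$ for all $p>0$, where $\mathfrak b_W$ is the base ideal of $W$. The space $W$ is invariant under $\operatorname{Aut}(X)$ and lies in the span of those $s_i$ for which $\lambda_i$ is maximal.

The collection of sheaves produced by the flow is therefore an invariant of $X$. I do not prove that $W$ is independent of the sequence of times. Nor do I identify the coefficient of $\log t$ in Theorem C; where Lam's expansion applies, it is finer in this respect.

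### Method

We transplant the singular soliton to $X$ and obtain metrics that are optimal up to an error $e^{-\ell}$, at distance $O(\ell)$ from a fixed metric (§4). A monotonicity formula compares the flow with these metrics (§5). Together they replace the Łojasiewicz–Simon inequality. The resulting decay makes the linearized flow bounded (§6).

## 2. Results used from the literature

Along a flow we write $h,\mu,H$ for the quantities at time $t$, and $\|\cdot\|_2$ for the $L^2(\mu)$ norm. We use $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$ and $\Box=\partial_t-\Delta$.

**(F1) Perelman's estimates.** We have $|h|+|\nabla h|+|\Delta h|\le C$ [ST], and the Sobolev constants are bounded [Ye, Zh]. These bounds are uniform for initial data in a compact subset of $\mathcal H$ [CS]. Moser iteration gives two standard consequences. If $u\geq 0$ is bounded and $\omega_t$-psh, then
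$$\sup u\le C\Big(1+\int u\,d\mu\Big).\tag{2.1}$$
If $\Box f\le f+a(\tau)$ for $\tau\in[t-1,t]$, then
$$\sup f_t\le C\|f_{t-1}\|_2+C\int_{t-1}^t|a| .\tag{2.2}$$

**(F2) Bergman kernels.** Give $V_m=H^0(X,-mK_X)$ the norm $\|s\|_t^2=\int|s|^2e^{-m\phi_t}d\mu$. By [TZ, §5],
$$\sup\,(|s|^2+m^{-1}|\nabla s|^2)e^{-m\phi_t}\le Cm^n\|s\|_t^2.\tag{2.3}$$
There is also $k_0$ such that orthonormal bases of $V_m$ satisfy
$$C^{-1}m^n\le\sum|s_i|^2e^{-m\phi_t}\le Cm^n\qquad(m\in k_0\mathbb N,\ t\ge0).\tag{2.4}$$
Indeed, [CW, Theorem 1.3] bounds the Bergman function of a fixed power $k_0(n,A)$ from below, at time zero, for all polarized Kähler–Ricci flows on $(-2,2)$ whose Sobolev constant, inverse volume, Ricci potential and scalar curvature are bounded by $A$. By (F1), the rescaled flows $(j\omega_{t+\tau/j},-jK_X)$ with $j\ge1$ and $t\ge2$ satisfy these bounds with a single $A$. Scaling back gives (2.4) for $t\ge2$. For $t\le2$, use the usual Bergman expansion after replacing $k_0$ by a multiple. Compare [KZ].

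**(F3) The limit** [CW; CSW, §3.2; DS]. Let $k$ be sufficiently divisible, and embed $X$ in $\mathbb P^N$ by $\|\cdot\|_t$-orthonormal bases of $V=V_k$. Every sequence of times tending to infinity has a subsequence along which:

- the images converge in the Hilbert scheme to a normal klt variety $Y$ with $\mathcal O_Y(1)\cong-kK_Y$;
- the $k\phi_t$, viewed as metrics on $\mathcal O(1)$, converge smoothly over $Y_{\rm reg}$ to a bounded metric $k\phi_Y$ with positive curvature.

The Ricci potential $h_Y$ of $\phi_Y$ is bounded, and $H(\phi_Y)=\lim H(\phi_t)=H_*$. Moreover, $H_*=0$ if and only if $X$ is K-semistable. We take $k$ divisible by $(n+1)k_0$.

**(F4) Geodesics.** A path $\gamma_\tau$ is a *subgeodesic* if $\gamma_{\operatorname{Re}\zeta}$ is psh on the product of $X$ with a strip. The geodesic joining two points of $\mathcal H$ is the largest subgeodesic whose boundary values lie below these points. It is $C^1$ with bounded Laplacian [Ch]. By maximality, on $[0,t]$ we have $|\dot\gamma|\le\|\gamma_t-\gamma_0\|_\infty/t$. Likewise, two geodesics $\gamma,\gamma'$ with the same terminal point have terminal velocities differing by at most $\|\gamma_0-\gamma_0'\|_\infty/t$.

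Let $E$ be the Monge–Ampère energy, so that $dE=\mathrm{MA}$. It is affine along geodesics. For bounded psh metrics,
$$E(\phi')-E(\phi)\le\int(\phi'-\phi)\,\mathrm{MA}(\phi),\tag{2.5}$$
and if $\phi'\ge\phi$ the right side is at most $(n+1)(E(\phi')-E(\phi))$.

We use three theorems of Berndtsson [B1, B2, B3].

- Along a geodesic, the distribution of $\dot\gamma_\tau$ under $\mathrm{MA}(\gamma_\tau)$ is independent of $\tau$.
- $\mathcal L$ is convex along subgeodesics.
- Let $\mathcal N_\phi$ be the squared norm on $V^*$ dual to $\int|s|^2e^{-(k+1)\phi}$. Along a subgeodesic, $\log\mathcal N_{\gamma_{\operatorname{Re}\zeta}}(\sigma(\zeta))$ is subharmonic for every holomorphic $V^*$-valued $\sigma$.

**(F5) Envelopes** [Da]. Let $w$ be the terminal velocity of the geodesic on $[0,1]$ from $\psi\in\mathcal H$ to $\phi\in\mathcal H$. Let $R_c$ be the largest psh metric below $\min(\phi,\psi+c)$. Then $\{R_c=\phi\}=\{w\le c\}$. On this set $\mathrm{MA}(R_c)=\mathrm{MA}(\phi)$. The rest of $\mathrm{MA}(R_c)$ is carried by $\{R_c=\psi+c\}$.

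## 3. The failure of the flow to be a geodesic

Put
$$\Gamma(t)=H(\phi_t)-H_*\ge0,\qquad q=-\Gamma',$$
$$P=\Delta h+|\nabla h|^2+h-H,\qquad P^+(t)=\sup_XP .$$
Since $\Box h=h-H$, we have
$$P=\dot h+|\nabla h|^2=-(\ddot\phi-|\nabla\dot\phi|^2).$$
Therefore
$$\phi_t+c(t)\ \text{ is a subgeodesic whenever }c''\ge P^+.\tag{3.1}$$

From $\dot\mu=(h-H)\mu$ and integration by parts,
$$\frac d{dt}\int f\,d\mu=\int(\Box f+Pf)\,d\mu.\tag{3.2}$$
In particular $\int P\,d\mu=0$, so $P^+\ge0$.

By the weighted Poincaré inequality [Fu], the quadratic form
$$Q(f)=\int|\nabla f|^2d\mu-\operatorname{Var}_\mu(f)$$
is nonnegative. Its polarization satisfies $Q(h,f)=-\int Pf\,d\mu$. Taking $f=h$ in (3.2) gives $q=Q(h)\ge0$.

**Lemma 3.1.** For $T\ge2$,
$$\int_T^\infty\big((P^+)^2+\|P\|_2^2+\|\nabla\nabla h\|_2^2\big)dt\le C\big(\Gamma(T/4)+e^{-T/4}\big).$$

*Proof.* The standard evolution equations are
$$\Box\dot h=\dot h+|\nabla\bar\nabla h|^2+q,\qquad \Box|\nabla h|^2=|\nabla h|^2-|\nabla\bar\nabla h|^2-|\nabla\nabla h|^2.$$
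Adding them, and then using (3.2) with $f=P$, gives
$$\Box P=P-|\nabla\nabla h|^2+q,\qquad \|\nabla\nabla h\|_2^2=\|P\|_2^2+q.\tag{3.3}$$
Since $|P|\le C$, (3.2) and (3.3) imply
$$\frac d{dt}\|P\|_2^2\le-2\|\nabla P\|_2^2+C\|P\|_2^2+Cq .$$
The Cauchy–Schwarz inequality for $Q$ gives $\|P\|_2^2=-Q(h,P)\le\sqrt q\,\|\nabla P\|_2$. Hence
$$\frac d{dt}\|P\|_2^2+\|P\|_2^2\le Cq .$$
It follows that $\|P_t\|_2^2\le C(e^{-t/2}+\Gamma(t/2))$, and then that $\int_t^\infty\|P\|_2^2$ obeys the same bound. Finally, (2.2) and (3.3) give
$$P^+(t)\le C\|P_{t-1}\|_2+C\int_{t-1}^tq.$$
Square this and integrate, using that $\int_0^\infty q=\Gamma(0)$ is bounded. ∎

## 4. Almost optimal metrics

Every bounded measurable function $v$ on $Y$ satisfies
$$\int(e^{-v}-1)\,\mathrm{MA}(\phi_Y)+\int v\,d\mu_{\phi_Y}+H_*=\int\big(e^{-v-h_Y}-1+v+h_Y\big)d\mu_{\phi_Y}\ge0.\tag{4.1}$$
We transfer this inequality to $X$ with an exponentially small error.

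**Proposition 4.1.** There are $C$ and metrics $\psi_\ell\in\mathcal H$, for $\ell\ge1$, such that $\|\psi_\ell-\psi_1\|_\infty\le C\ell$ and, for all continuous $v$,
$$\int(e^{-v}-1)\,\mathrm{MA}(\psi_\ell)+\int v\,d\mu_{\psi_\ell}+H_*\ge-Ce^{\|v\|_\infty-\ell}.\tag{4.2}$$

Fix one flow and one limit $Y$ as in (F3). We first approximate $\phi_Y$ by metrics on the ambient space. The use of effective finite generation and the partial $C^0$ estimate to obtain polynomial gradient bounds follows Guo–Kołodziej–Song–Sturm [GKSS].

**Lemma 4.2.** There are $A,C$ such that for every $\varepsilon\in(0,1)$ there is a smooth positively curved metric $\Phi$ on $\mathcal O_{\mathbb P^N}(1)$ with
$$|\Phi-\Phi_{FS}|\le C,\qquad \operatorname{Lip}(\Phi-\Phi_{FS})\le C\varepsilon^{-A},\qquad |\Phi/k-\phi_Y|\le\varepsilon\ \text{ on }Y_{\rm reg}.$$

*Proof.* In this proof give $V_m$ the norm $m^{n/2}\|\cdot\|_t$. By (2.4), an orthonormal basis satisfies $|s|^2:=\sum|s_i|^2\asymp e^{m\phi_t}$. All bounds below are uniform in $t$ and in $m\in k_0\mathbb N$.

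For $1\le j\le 2n+1$, multiplication $V_m\otimes V_{jm}\to V_{(j+1)m}$ is bounded, because $|\sum s_if_i|^2\le|s|^2\sum|f_i|^2$.

For $n+1\le j\le 2n+1$ it also has a bounded right inverse. To see this, let $\phi_G=((j-n-1)m+1)\phi_t$. Skoda's division theorem [Sk], in the projective form of [Siu], writes each $f\in V_{(j+1)m}$ as $\sum s_if_i$ with
$$\int\frac{\sum|f_i|^2\,e^{-\phi_G}}{|s|^{2(n+1)}}\le(n+1)\int\frac{|f|^2e^{-\phi_G}}{|s|^{2(n+2)}} .$$
Since $|s|^2\asymp e^{m\phi_t}$, this is the required bound.

Let $l=(n+1)m$. Dividing $n+1$ times gives a bounded right inverse of $V_m^{\otimes(n+1)}\otimes V_l\to V_{2l}$. This map factors through a bounded map to $V_l\otimes V_l$. Hence
$$V_l\otimes V_l\to V_{2l}\quad\text{is uniformly bounded and has a uniformly bounded right inverse.}\tag{4.3}$$

We now define Hermitian norms on $V^{\otimes2^j}$ inductively, so that the quotient norm on $V_{2^jk}$ is the given one. Start with the tensor square of the previous norm, and alter it on the orthogonal complement of the kernel of multiplication. By (4.3), this changes the norm by at most a fixed factor.

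Using the dual norms, set
$$\Phi_j(x)=2^{-j}\log\|x^{\otimes2^j}\|^2,\qquad x\in V^*\setminus0 .$$
These are smooth positively curved metrics on $\mathcal O_{\mathbb P^N}(1)$, and $\Phi_0$ is $\Phi_{FS}$ up to a fixed constant. Uniformly equivalent Hermitian norms have uniformly equivalent Fubini–Study forms. Therefore
$$|\Phi_{j+1}-\Phi_j|\le C2^{-j},\qquad i\partial\bar\partial\Phi_{j+1}\le C\,i\partial\bar\partial\Phi_j.$$
So $\Phi_j-\Phi_{FS}$ is uniformly bounded, and its Laplacian grows at most exponentially in $j$. By elliptic estimates on $\mathbb P^N$, so does its Lipschitz constant. On the image of $X$, (2.4) gives $\Phi_j=k\phi_t+O(2^{-j})$.

Choose $j$ so that $2^{-j}$ is comparable to a small fixed multiple of $\varepsilon$. Identify $V$ with $\mathbb C^{N+1}$ by the bases of (F3), and pass to a subsequence of times along which the norms on $V^{\otimes 2^j}$ converge. The limit of $\Phi_j$ is the required metric. ∎

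*Proof of Proposition 4.1.*

**Step 1: a family.** The point $[Y]$ lies in the closure of the $GL_{N+1}$-orbit of $[X]$. By curve selection there are a smooth pointed algebraic curve, with local coordinate $z$, and a rational map $g(z)$ to $GL_{N+1}$, such that the varieties $X_z=g(z)X$ form a flat family $\mathcal X$ with central fibre $Y$. We work over a small disc $D$. Then $\|g(z)^{\pm1}\|\le|z|^{-C}$.

The space $\mathcal X$ is normal, since its fibres are. The class $kK_{\mathcal X/D}+\mathcal O(1)$ is trivial away from the irreducible principal divisor $Y$, so it is trivial. Fix a trivialization. Through it, a metric on $\mathcal O(1)$, divided by $k$, gives a metric on each $-K_{X_z}$.

Choose a linear projection $\pi$ to $\mathbb P^n$ whose centre misses $Y$, and hence all nearby fibres. Let $k\theta$ be the pullback of the Fubini–Study metric to $\mathcal O(1)=\pi^*\mathcal O(1)$. Let $\nu_z=e^{-\theta}$ be the resulting volume form on $X_z$. Choose a nonzero homogeneous polynomial $F$ on $\mathbb P^n$, of degree $d\geq1$, such that $\pi|_Y$ is étale over $\{F\ne0\}$. Write $|F|\le1$ for its pointwise norm.

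We claim that for some $a\in(0,1/2)$,
$$\int_{X_z}|F|^{-2a}\,d\nu_z\le C\qquad\text{for all small }z,\text{ including }z=0.\tag{4.4}$$
For small $a$ the pair $(Y,a\operatorname{div}F)$ is klt, which settles $z=0$. By inversion of adjunction [KM, Theorem 5.50], $(\mathcal X,Y+a\operatorname{div}F)$ is plt near $Y$. On a log resolution, in local coordinates with $z=\prod x_i^{b_i}$, we thus have
$$|F|^{-2a}\,\nu_z\wedge|dz/z|^2\asymp\prod|x_i|^{2A_i}|dx_i/x_i|^2 .$$
Here all $A_i>0$, except that $A_i=0$ for the strict transform of $Y$. On a fibre, eliminate one coordinate with $b_i>0$, choosing that of the strict transform if it is present. The remaining density is bounded by a fixed integrable function. This proves (4.4).

**Step 2: matching sheets.** Push the trivializing section of $-kK_{\mathcal X/D}-\mathcal O(1)$ forward by $d\pi$. By normality, we obtain a holomorphic section $\Xi$ of $\pi^*(-kK_{\mathbb P^n}-\mathcal O(1))$ on $\mathcal X$. Up to a constant factor,
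$$\nu_z=|\Xi|^{-2/k}\pi^*\omega_{FS}^n .$$

By flatness, the finite map $(\pi,z):\mathcal X\to\mathbb P^n\times D$ is étale along $Y\cap\{F\neq0\}$. The Nullstellensatz gives $b$ such that $|F|^b\le C|z|$ on its branch locus and $|F|^b\le C|\Xi|$ on $Y$. The map is therefore a covering over $\{|F|>\varepsilon^2\}\times\{|z|<c\varepsilon^{2b}\}$. Lifting the discs gives biholomorphisms
$$T_z:Y\cap\{|F|>\varepsilon^2\}\to X_z\cap\{|F|>\varepsilon^2\}.$$
They commute with $\pi$, depend holomorphically on $z$, and satisfy $T_0=\mathrm{id}$.

For fixed $y$, both $T_zy$ and $\Xi(T_zy)$ are uniformly bounded holomorphic functions of $z$, with values in a fixed fibre of a vector bundle over $\mathbb P^n$. The Schwarz lemma gives
$$\operatorname{dist}(T_zy,y)+\Big|\frac{\Xi(T_zy)}{\Xi(y)}-1\Big|\le C|z|\varepsilon^{-4b}.$$
Take $z=\varepsilon^{A+4b+2}$ with $\varepsilon$ small, and put
$$\phi'=\theta+(\phi_Y-\theta)\circ T_z^{-1}.$$
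Then $T_z^*\omega_{\phi'}=\omega_{\phi_Y}$. With $\Phi$ from Lemma 4.2, on $\{|F|>\varepsilon^2\}$ we have
$$|\phi'-\Phi/k|\le2\varepsilon,\qquad T_z^*\nu_z=(1+O(\varepsilon))\nu_0 .\tag{4.5}$$

**Step 3: gluing.** Let $\chi=\frac1{kd}\log(|F|^2/\varepsilon^2)$. The metric $\theta+\chi$ is flat where $F\ne0$. On $X_z$ define
$$\psi=\widetilde{\max}\big\{(1-\varepsilon)\phi'+\varepsilon(\theta+\chi),\ (1-\varepsilon)\Phi/k+\varepsilon\theta\big\},$$
where $\widetilde\max$ is a regularized maximum that equals the maximum when the entries differ by at least $\varepsilon$.

By (4.5), $\psi$ equals the first entry on $G=\{\chi>3\}$, and the second where $\chi<-3$. The latter set contains $\{|F|\le\varepsilon^2\}$, so we extend $\psi$ there by the second entry. Both entries have positive curvature. Thus $\psi$ is a smooth positively curved metric on $-K_{X_z}$, and $|\psi-\Phi_{FS}/k|\le C$.

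On $G$ we have
$$T_z^*\mathrm{MA}(\psi)=(1-\varepsilon)^n\mathrm{MA}(\phi_Y),\qquad T_z^*e^{-\psi}=\big(1+O(\varepsilon|\log\varepsilon|)\big)e^{-\phi_Y}.$$
Off $G$ we have $|F|\le C\varepsilon$. By (4.4), this set has mass $O(\varepsilon^{a})$ for $e^{-\psi}$ and for $e^{-\phi_Y}$. The same holds for $\mathrm{MA}(\phi_Y)$, because $h_Y$ is bounded. It then holds for $\mathrm{MA}(\psi)$, because both are probability measures.

Given $v$ on $X_z$, apply (4.1) to the function equal to $v\circ T_z$ on $T_z^{-1}G$ and to zero elsewhere. This gives (4.2) for $\psi$, with error $C\varepsilon^ae^{\|v\|_\infty}$.

Finally, pull $\psi$ back to $X$ by $g(z)$. After adding a constant, it is within $C|\log z|\le C|\log\varepsilon|$ of a fixed metric. Choose $\varepsilon^a=ce^{-\ell}$ with $c$ small. ∎

## 5. A monotonicity formula

For $\psi,\phi\in\mathcal H$, let $v$ be the terminal velocity of the geodesic on $[0,t]$ from $\psi$ to $\phi$. Define
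$$S_t(\psi,\phi)=t\int(e^{-v}-1)\,\mathrm{MA}(\phi).$$
The pairing of this exponential integral with $H$ goes back to He [He]. The argument below is modelled on the classical Lyapunov function $\frac12|x_t-y|^2+t(f(x_t)-f(y))$ for the gradient flow of a convex function $f$.

**Lemma 5.1.** For all $\phi'\in\mathcal H$,
$$S_t(\psi,\phi')\ge S_t(\psi,\phi)-\int(\phi'-\phi)e^{-v}\,\mathrm{MA}(\phi).$$

*Proof.* Use the notation of (F5), so that $w=tv$. Let $R'_{c'}$ be the envelope of $\min(\phi',\psi+c')$. By (2.5) and (F5),
$$E(R'_{c'})-E(R_c)\le\int_{\{w\le c\}}(\phi'-\phi)\,\mathrm{MA}(\phi)+(c'-c)\int_{\{w>c\}}\mathrm{MA}(\phi).\tag{5.1}$$
Taking $\phi'=\phi$ shows that $c\mapsto E(R_c)$ is concave, with derivative $\int_{\{w>c\}}\mathrm{MA}(\phi)$ almost everywhere. It equals $E(\phi)$ for large $c$. Hence $E(\phi)-E(R_c)=\int(w-c)_+\mathrm{MA}(\phi)$.

Since $\int w\,\mathrm{MA}(\phi)=E(\phi)-E(\psi)$, we get
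$$\int(c-w)_+\,\mathrm{MA}(\phi)=E(\psi)+c-E(R_c).$$
Integrating against $t^{-1}e^{-c/t}dc$ gives
$$S_t(\psi,\phi)+t=\frac1t\int_{\mathbb R}\big(E(\psi)+c-E(R_c)\big)e^{-c/t}dc.$$
Subtract this from the same formula for $\phi'$, and use (5.1) with $c'=c$. ∎

Now fix $\psi\in\mathcal H$ and any flow $\phi_t$. Let $v_t$ be the terminal velocity of the geodesic on $[0,t]$ from $\psi$ to $\phi_t$. Put
$$x=\dot\phi_t-v_t,\qquad I(t)=\int(xe^x-e^x+1)\,d\mu,$$
$$U(t)=S_t(\psi,\phi_t)+\mathcal L(\phi_t)-\mathcal L(\psi)+tH_* .$$

**Proposition 5.2.** The function $U$ is locally Lipschitz on $(0,\infty)$, and almost everywhere
$$U'=-I-\Gamma.\tag{5.2}$$
If $v_t\le\dot\phi_t+\eta(t)$ on $X$, with $\eta(t)\ge0$, then
$$U'+e^{-\eta}\,\frac Ut\le-\Gamma.\tag{5.3}$$

*Proof.* Lemma 5.1, applied in both directions, gives the Lipschitz property. It also gives
$$S_{t'}(\psi,\phi_{t'})\ge t'\int(e^{-tv_t/t'}-1)\,\mathrm{MA}(\phi_t)-\int(\phi_{t'}-\phi_t)e^{-tv_t/t'}\,\mathrm{MA}(\phi_t),$$
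with equality at $t'=t$. The right side is smooth in $t'$. So at each point of differentiability,
$$\frac d{dt}S_t(\psi,\phi_t)=\int\big(e^{-v_t}(1+v_t-\dot\phi_t)-1\big)\mathrm{MA}(\phi_t)=-I,$$
where we used $e^{-v_t}\mathrm{MA}(\phi_t)=e^x\mu$. Since $\frac d{dt}\mathcal L(\phi_t)=-H$, this proves (5.2).

Convexity gives $\mathcal L(\phi_t)-\mathcal L(\psi)\le t\int v_t\,d\mu$. As $v_t=-h-x$, it follows that
$$U/t\le\int(e^x-1-x)\,d\mu-\Gamma .$$
For $x\ge-\eta$ we have $e^x-1-x\le e^\eta(xe^x-e^x+1)$. Indeed, both functions vanish at $0$, and the ratio of their derivatives is $\int_0^1e^{-xy}dy\le e^\eta$. Thus $U/t\le e^\eta I$, and (5.3) follows from (5.2). ∎

**Proposition 5.3.** Let $\hat v_t$ be the terminal velocity of the geodesic on $[0,t]$ from $\phi_0$ to $\phi_t$. For $T\ge2$,
$$\Gamma(T)\le C\frac{\log^2T}{T^2},\tag{5.4}$$
$$\int_T^\infty\big(P^++\|P\|_2+\|\nabla\nabla h\|_2\big)dt\le C\frac{\log T}{\sqrt T},\tag{5.5}$$
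$$\int_T^\infty\|\dot\phi_t-\hat v_t\|_2\,\frac{dt}t\le C\frac{\log T}T.\tag{5.6}$$
The constant is uniform for $\phi_0$ in a compact subset of $\mathcal H$.

*Proof.* We may assume that $T$ is large. Take $\ell=2\log T$ and $\psi=\psi_\ell$ from Proposition 4.1. All constants below depend only on that proposition, on (F1), and on $\|\phi_0-\psi_1\|_\infty$.

Since $\|\phi_t-\psi\|_\infty\le C(\ell+t)$, the geodesic velocities are uniformly bounded for $t\ge\ell$, and $U(\ell)\le C\ell$.

By (F4), $S_t$ can also be computed from the initial velocity $v^0$, and $\mathcal L(\phi_t)-\mathcal L(\psi)\ge t\int v^0d\mu_\psi$. So (4.2) gives
$$U(t)\ge-Cte^{-\ell}\qquad(t\ge\ell).\tag{5.7}$$

Suppose that $v_t\le\dot\phi_t+\eta(t)$ for $t\ge\ell$. Set
$$m(t)=\exp\int_\ell^te^{-\eta(\tau)}\frac{d\tau}\tau\le \frac t\ell .$$
By (5.3), $(mU)'\le-m\Gamma$. Since $\Gamma$ is nonincreasing, (5.7) yields
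$$\Gamma(T)\int_\ell^Tm\,dt\le C\ell+CT^2e^{-\ell}\le C\ell.\tag{5.8}$$
We apply this twice.

*First application.* Take $\eta$ to be a large constant, and let $\kappa=e^{-\eta}$. Then $m=(t/\ell)^\kappa$, so $\Gamma(T)\le C(\log T/T)^{1+\kappa}$ for all large $T$. By Lemma 3.1 and the Cauchy–Schwarz inequality, $\int_T^{2T}P^+\le CT^{-\alpha}$ for some $\alpha\in(0,1)$. Hence
$$\int_0^t\tau P^+(\tau)\,d\tau\le Ct^{1-\alpha}\qquad(t\ge1).$$

*Second application.* Define $c$ on $[0,t]$ by
$$c''=P^+,\qquad c(0)=-\|\psi-\phi_0\|_\infty,\qquad c(t)=0.$$
By (3.1), $\phi_\tau+c(\tau)$ lies below the geodesic from $\psi$ to $\phi_t$, and it touches this geodesic at $\tau=t$. Therefore
$$v_t-\dot\phi_t\le c'(t)=\frac1t\Big(\|\psi-\phi_0\|_\infty+\int_0^t\tau P^+d\tau\Big)\le C\Big(\frac\ell t+t^{-\alpha}\Big).$$
Take the last expression as $\eta$. Then $\int_\ell^\infty\eta\,dt/t\le C$, so $m(t)\ge t/(C\ell)$. Now (5.8) gives (5.4). Lemma 3.1 and summation over dyadic intervals give (5.5).

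The monotonicity of $mU$ also gives $U(T/2)\le C\ell^2/T$. Since $x$ is bounded, $\|x\|_2^2\le CI$. Thus (5.2) and (5.7) imply
$$\int_{T/2}^T\|\dot\phi_t-v_t\|_2^2\,dt\le C\big(U(T/2)-U(T)\big)\le C\ell^2/T.$$
By (F4), $|v_t-\hat v_t|\le C\ell/t$. Hence $\int_{T/2}^T\|\dot\phi_t-\hat v_t\|_2\,dt\le C\log T$. Summing over dyadic intervals gives (5.6). ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Let $\phi^y_t$ be the flow starting at $(1-y)\phi_0+y\phi_0'$, for $y\in[0,1]$. These initial data lie in a compact set determined by $\mathcal K$, so (F1) and (5.5) hold uniformly.

The function $u=\partial_y\phi_t^y$ satisfies
$$\Box u=u-\bar u,\qquad \bar u=\int u\,d\mu,\qquad u_0=\phi_0'-\phi_0.$$
By (3.2),
$$\frac d{dt}\operatorname{Var}_\mu(u)=-2Q(u)+\int P(u-\bar u)^2d\mu\le P^+\operatorname{Var}_\mu(u),$$
$$\Big|\frac{d\bar u}{dt}\Big|=\Big|\int P(u-\bar u)\,d\mu\Big|\le\|P\|_2\operatorname{Var}_\mu(u)^{1/2}.$$
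Both $P^+$ and $\|P\|_2$ are integrable in time, by (5.5). Therefore $\|u_t\|_2\le C\|u_0\|_\infty$ for all $t$.

For $t\ge1$ apply (2.2) to $\pm u$, and for $t\le1$ use the maximum principle. This gives $\|u_t\|_\infty\le C\|u_0\|_\infty$. Integrating in $y$ proves the theorem. ∎

### Proof of Theorem B

The first two estimates are (5.4) and (5.5). It remains to treat the embeddings.

Let $\Pi$ be the $L^2$ projection onto $V$. The time derivative of the inner product on $V$ is represented by the self-adjoint operator
$$B_ts=\Pi\big(((k+1)h-H)s\big).$$
As in [CSW], evolve an orthonormal basis by $\dot s_i=-\frac12B_ts_i$. It remains orthonormal.

Let $\xi=g^{i\bar j}h_{\bar j}\partial_i$. On sections of $-mK_X$ define $\mathcal Ds=\nabla_\xi s+mhs$. This is a derivation, and $\bar\partial\mathcal Ds=\nabla_{\bar\partial\xi}s$ when $s$ is holomorphic. For $s\in V$, Hörmander's estimate and (2.3) give
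$$\|\mathcal Ds-\Pi\mathcal Ds\|_t\le C\|\nabla\nabla h\|_2\|s\|_t.$$
The divergence of $\xi$ with respect to $\mu$ is $\Delta h+|\nabla h|^2$. Integration by parts therefore gives $\Pi\mathcal Ds=B_ts-\Pi(Ps)$. Using (2.3) and (3.3), we obtain
$$\|\mathcal Ds-B_ts\|_t\le C\|\nabla\nabla h\|_2\|s\|_t.\tag{6.1}$$

Fix $m=2^j$ so large that taking degree $m$ equations embeds the Hilbert scheme in a Grassmannian. We measure distances by the chordal metric there. The point $[X_t]$ is the kernel of
$$\rho_t:\operatorname{Sym}^m\mathbb C^{N+1}\to V_{mk},\qquad F\mapsto F(s_0(t),\dots,s_N(t)).$$
Let $F_t$ be a smooth path with $F_t\in\ker\rho_t$. Differentiating $F_t(s(t))=0$ in time, and also applying $\mathcal D$ to it, gives
$$\rho_t\dot F_t=\tfrac12\sum_i\partial_iF_t(s)\,(B_t-\mathcal D)s_i .$$
By (2.3) and (6.1), the right side has norm at most $C\|\nabla\nabla h\|_2|F_t|$. By (4.3), $\rho_t$ has a uniformly bounded right inverse. So the component of $\dot F_t$ orthogonal to $\ker\rho_t$ satisfies the same bound.

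Thus $[X_t]$ moves with speed at most $C\|\nabla\nabla h\|_2$. By (5.5) it converges at the stated rate, and (F3) identifies the limit. ∎

## 7. Proof of Theorem C

By Theorem A it suffices to treat one flow. Let $\mathcal N_t=e^{-\mathcal L(\phi_t)}\mathcal N_{\phi_t}$ be the squared norm on $V^*$ dual to $\|\cdot\|_t^2$. Write $\mathrm{ev}\in V^*$ for evaluation at a point of $X$ in a local frame. By (2.4) and (5.4),
$$\phi_t=\frac1k\log\mathcal N_t(\mathrm{ev})+O(1),\qquad \mathcal L(\phi_t)=-H_*t+O(1).\tag{7.1}$$

**Step 1: the leading term.** This step recovers the filtration of [CSW]. Put
$$c(t)=-\int_0^t\int_\tau^\infty P^+=o(t),\qquad \tilde{\mathcal N}_t=e^{H_*t}\mathcal N_{\phi_t+c(t)}=e^{o(t)}\mathcal N_t .$$
Write $\tilde{\mathcal N}_T(\sigma)=\tilde{\mathcal N}_0(e^{TA_T/2}\sigma)$, with $A_T$ self-adjoint for $\tilde{\mathcal N}_0$. The $A_T$ are bounded, because $\dot\phi$ and $c'$ are.

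By (3.1) and (F4), the function $\log\tilde{\mathcal N}_{\operatorname{Re}\zeta}(e^{(t-\zeta)A_T/2}\sigma)$ is subharmonic and bounded on the strip $0\le\operatorname{Re}\zeta\le T$. The maximum principle gives
$$\tilde{\mathcal N}_t(\sigma)\le\tilde{\mathcal N}_0(e^{tA_T/2}\sigma)\qquad(0\le t\le T).$$
Taking determinants shows that $\operatorname{tr}A_t$ is nondecreasing. Let $A_\infty$ be a limit point of $A_T$ as $T\to\infty$. Then $\tilde{\mathcal N}_t\le\tilde{\mathcal N}_0(e^{tA_\infty/2}\,\cdot)$, and the ratio of the determinants is $e^{o(t)}$. So these two forms agree up to factors $e^{o(t)}$.

Let $\sigma_i$ be an orthonormal eigenbasis of $A_\infty$, with eigenvalues $\lambda_i$. Let $s_i$ be the dual basis, and set
$$\beta_t=\frac1k\log\sum e^{\lambda_it}|s_i|^2.$$
We have shown that
$$\log\mathcal N_t(\sigma_i)=\lambda_it+o(t),\qquad\phi_t=\beta_t+o(t).\tag{7.2}$$

The path $\beta_t$ is a subgeodesic. The geodesics on $[0,T]$ from $\beta_0$ to $\beta_T$ therefore increase with $T$, and their velocities are uniformly bounded. Their regularized limit is a weak geodesic ray $r_t\ge\beta_t$. It satisfies $E(r_t)=E(\beta_0)+at$, where
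$$a=\lim E(\beta_t)/t=\lim E(\phi_t)/t.$$

**Step 2: the logarithmic error.** Let $\mathcal F$ be either $-E$ or $\phi\mapsto\log\mathcal N_\phi(\sigma_i)$. It is convex along geodesics. Its differential at $\phi_t$ is a measure with uniformly bounded density with respect to $\mu$. For $-E$ this follows from (F1). In the second case the density is $(k+1)|s|^2e^{-k\phi_t}$ for a unit section $s$, and (2.3) applies.

Put $f(t)=\mathcal F(\phi_t)-\mathcal F(\phi_0)$. By convexity,
$$f(t)\le t\,d\mathcal F(\hat v_t)\le tf'(t)+Ct\|\dot\phi_t-\hat v_t\|_2 .$$
So $(f/t)'\ge-C\|\dot\phi_t-\hat v_t\|_2/t$, and (5.6) gives
$$f(t)\le t\lim_{\tau\to\infty}\frac{f(\tau)}\tau+C\log t.$$
Together with (7.1), this says that for $t\ge2$,
$$\mathcal N_t(\sigma_i)\le t^Ce^{\lambda_it},\qquad E(\phi_t)\ge at-C\log t.$$

Since $\mathrm{ev}=\sum s_i\sigma_i$, the first inequality gives
$$\phi_t\le\beta_t+C\log t\le r_t+C\log t.$$
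Thus $u=r_t-\phi_t+C\log t$ is a nonnegative bounded $\omega_t$-psh function. The second inequality gives
$$\int u\,\mathrm{MA}(\phi_t)\le(n+1)\big(E(\phi_t+u)-E(\phi_t)\big)\le C'\log t.$$
By (2.1), $\beta_t\le r_t\le\phi_t+C''\log t$. This proves the expansion.

**Step 3: the three growth rates.** Write $O_t=\operatorname{osc}(\phi_t-\phi_0)$. Case 1 follows from Theorem A by comparison with a stationary flow.

In case 3 we have $H_*>0$. Jensen's inequality gives
$$\frac d{dt}(\mathcal L-E)(\phi_t)=-H+\int h\,\mathrm{MA}(\phi_t)\le-H_*.$$
The change in $\mathcal L-E$ is at most $O_t$ in absolute value. Hence $H_*t\le O_t\le Ct$.

In case 2 we have $H\to0$. Since $h$ is bounded and $H=\int(e^{-h}-1+h)\,d\mu$, we have $\|h\|_2^2\le CH$. Thus $\|B_t\|\le C\sqrt H\to0$, and all $\lambda_i$ vanish. Step 2 gives $O_t\le C\log t$.

For the lower bound, note that $Y$ is Kähler–Einstein, so $Y\not\cong X$. Let $[X_0]$ be the initial embedding in Theorem B. The function
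$$R\mapsto\min\{\operatorname{dist}(g[X_0],[Y]):\|g\|\|g^{-1}\|\le R\}$$
is positive and semialgebraic, so it is at least $cR^{-C}$. Comparing the $L^2$ norms at times $0$ and $t$ shows that $X_t=g_tX_0$ with $\|g_t\|\|g_t^{-1}\|\le e^{(k+1)O_t}$. Theorem B now gives
$$e^{-CO_t}\le Ct^{-1/2}\log t.$$
Hence $O_t\ge c\log t$ for large $t$. ∎

**Sharpness of the power $t^{-2}$.** In case 2, a bound $H\le Ct^{-2-\delta}$ with $\delta>0$ would make $\|B_t\|$ integrable. By (7.1), $O_t$ would then be bounded, which is false.

**The integrals of [PSS].** The criterion of [PSS] concerns $Z_t=\int e^{-p\varphi_t}d\mu_{\phi_0}$ for $p>1$. Up to a bounded constant, their potential is defined by $\mu_{\phi_t}=e^{-\varphi_t}\mu_{\phi_0}$. We claim that
$$cO_t-C\le\log Z_t\le pO_t .$$
The upper bound holds because $\sup\varphi_t\ge0$. For the lower bound, Tian's estimate $\int e^{-\alpha(\varphi_t-\sup\varphi_t)}d\mu_{\phi_0}\le C$, for small $\alpha>0$, and Hölder's inequality applied to $1=\int e^{-\varphi_t}d\mu_{\phi_0}$ give $\sup\varphi_t\le C(1+\log Z_t)$. Applying (2.1) to $(-\varphi_t)_+$, and then Jensen's inequality, gives the same bound for $-\inf\varphi_t$.

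So in the three cases of Theorem C, $Z_t$ is respectively bounded, of polynomial growth, and of exponential growth.

## 8. Proof of Theorem D

Use the flow of §7. Pass to a subsequence along which $\mathcal N_{t_j}/\operatorname{tr}\mathcal N_{t_j}$ converges to a nonzero semipositive form $\mathcal N_\infty$ on $V^*$. Let $W\subset V$ be the annihilator of its kernel. Then $\mathcal N_\infty(\mathrm{ev})=\sum|w_i|^2$ for some basis $w_i$ of $W$.

On semipositive forms $\mathcal N$, the quantity $\sup_X\mathcal N(\mathrm{ev})e^{-k\phi_0}$ is comparable to $\operatorname{tr}\mathcal N$, by compactness. So (7.1) and Theorem A show that every flow $\phi'_t$ satisfies
$$\phi'_t-\sup(\phi'_t-\phi'_0)=\frac1k\log\frac{\mathcal N_t(\mathrm{ev})}{\operatorname{tr}\mathcal N_t}+O(1),$$
uniformly in $t$. Passing to the limit gives $\psi=\frac1k\log\sum|w_i|^2+O(1)$ almost everywhere. The bound holds everywhere because both metrics are psh. The formula for $\mathcal J(p\psi)$ follows.

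If $f\in\operatorname{Aut}(X)$, then $f^*\phi_t$ is also a flow. By Theorem A, the forms $f^*\mathcal N_t$ and $\mathcal N_t$ are uniformly equivalent. Hence $f^*\mathcal N_\infty$ and $\mathcal N_\infty$ have the same kernel, and $f$ preserves $W$.

Finally, (7.2) gives $\mathcal N_\infty(\sigma_i)=0$ whenever $\lambda_i$ is not maximal. Thus $W$ lies in the span of the $s_i$ with maximal $\lambda_i$. ∎
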